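\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ab}{\bar\alpha}
\newcommand{\per}{\mathrm{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Stability of Matter in Quantized Yang--Mills Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove stability of matter for colour-charged fermions coupled to a quantized Yang--Mills field in
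three space dimensions. The field has the Kogut--Susskind Hamiltonian, with any compact connected
gauge group, any bare coupling and the exact Gauss law. Once the vacuum energy and a constant static
self-energy per particle are subtracted, $N$ non-relativistic spinless fermions have energy at least
$-CN$. The constant depends on the field only through a renormalized coupling and the length at which
that coupling is fixed. In this sense the bound is uniform in the ultraviolet cutoff. Relativistic
spinless fermions are stable if the renormalized coupling is small at short distances, however large
it becomes at long distances. With spin we obtain a bound that depends on the cutoff. The main step is
a non-perturbative form of Onsager's electrostatic inequality: every configuration of static charges
is bounded below by rock-salt crystals whose spacings are controlled by the nearest-neighbour
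distances. It follows from reflection positivity and a way of cutting space that keeps clear of the
charges.
\end{abstract}

\section{Introduction}\label{sec:intro}

Matter is extensive because the binding energy per particle stays bounded as particles are added. For
Coulomb forces this is the theorem of Dyson and Lenard~\cite{DL67} and of Lieb and
Thirring~\cite{LT75}; see~\cite{LS10} for the theory that grew out of it. Reuvers, Solovej and
Stuart~\cite{RSS} recently proved it for colour charges in a classical non-abelian gauge field. They
also found the limit of that description. A relativistic quark and antiquark collapse at couplings
typical of hadrons, since a classical field cannot weaken its coupling at short distances. They
concluded that the field has to be quantized, and left this case open, even with an ultraviolet
cutoff~\cite[Sect.~3.6, Problem~5]{RSS}.

This paper treats the quantized field. To keep gauge invariance we put it on a lattice of spacing $a$,
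with bare coupling $g$ and Hamiltonian $H_f$. The energy of $N$ particles is
\begin{equation}\label{eq:H}
H=\sum_{i=1}^NT_i+\bigl(H_f-E^0\bigr)-\sum_{i=1}^N\mu_i .
\end{equation}
Here $T_i$ is a covariant kinetic energy, $E^0$ is the vacuum energy, and the number $\mu_i$ is the
self-energy of a static charge. No pair potential appears. The forces come from the Gauss law, which is
imposed on the states.

For fixed $a$ a linear lower bound is trivial, since $H\ge-\sum_i\mu_i$. But $\mu_i$ is of order
$g^2/a$, so this bound says only that the lattice has removed the Coulomb singularity. The question is
whether there is a bound that survives as $a\to0$. The bare coupling changes in this limit, so such a
bound has to be expressed in renormalized quantities. We fix a length $\ell_0$ and let $\mu_i$ be half
the energy of a static pair at distance $\ell_0$. We define a running coupling $\alpha(\ell)$ from
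static energies, and let $\ab$ be its largest value at lengths $\ell\le\ell_0$. For non-relativistic
spinless fermions with $q$ internal states and masses at most $M$, the ground state energy then obeys
\begin{equation}\label{eq:mainintro}
\cE_N\ \ge\ -\Bigl(Cq^{2/3}M\ab^2+\frac{\ab}{\ell_0}\Bigr)N .
\end{equation}
The constant $C$ is universal. The inequality holds for all $g$, all $a$ and all compact connected
gauge groups.

Two obstacles separate this problem from those treated before.
\begin{enumerate}[leftmargin=2em,itemsep=2pt]
\item \emph{The interaction is not known.} Gluons carry colour and interact with each other. The energy
of $N$ static charges is the ground state energy of an interacting field theory. It is not a sum over
pairs, and it is not known explicitly even for $N=2$.
\item \emph{The self-energy must cancel exactly.} In~\cite{RSS} it is removed by normal ordering. What
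is removed there is a function of the gauge field, so it is not a constant once the field is quantized.
In~\eqref{eq:H} only a number is subtracted. This number has no explicit formula, and an estimate that
loses a fixed fraction of it loses the uniformity in $a$.
\end{enumerate}

\subsection{Summary of results}

Theorem~\ref{thm:crystal} bounds the energy of any configuration of static charges from below by
energies of rock-salt crystals. Theorem~\ref{thm:electro} turns this into an electrostatic inequality
with the renormalized coupling. Theorem~\ref{thm:S} is~\eqref{eq:mainintro}. Theorem~\ref{thm:R} gives
stability for relativistic spinless fermions when $\ab$ is small, with no condition at lengths beyond
$\ell_0$. Theorem~\ref{thm:P} includes the Zeeman term, at the price of a constant that depends on $a$.
Theorem~\ref{thm:weak} shows that, at weak bare coupling and over a growing range of lengths, the pair
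potential is the lattice Coulomb potential and $\alpha(\ell)$ is comparable to $g^2$.

We do not construct the continuum limit of the field, and we do not prove asymptotic freedom. Neither
is used. Section~\ref{sec:disc} explains how the results relate to them.

\subsection{Earlier work}

For electric charges, stability with a quantized field was proved by Bugliaro, Fr\"ohlich and
Graf~\cite{BFG96}, by Fefferman, Fr\"ohlich and Graf~\cite{FFG97} and, for Dirac particles, by Lieb and
Loss~\cite{LL02}. There the field is free, the Coulomb potential is explicit, and its constant
self-energy is dropped. The cutoff acts on the vector potential in the kinetic energy and leaves the
Coulomb singularity in place. The bounds with spin depend on this cutoff. Our setting is the
non-abelian counterpart: we allow any gauge-covariant cutoff in the kinetic energy, or none, and the
limit $a\to0$ restores the Coulomb singularity.

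For a classical non-abelian field, \cite{RSS} proves an electrostatic inequality of Onsager's
type~\cite{On39} and combines it with nearest-neighbour bounds on the kinetic energy, as
in~\cite{FL86,LY88}. We keep this division into two steps.

In lattice gauge theory, reflection positivity~\cite{OS78} is known to make the potential of one static
pair increasing, concave and at most linear~\cite{Se78,Ba86}. Chessboard estimates were developed
in~\cite{FILS78}, and used in~\cite{FILS80} to prove rock-salt order in lattice Coulomb gases. Versions
for blocks of unequal length appear in~\cite{GLL06}, and a recursive version in infinite volume
in~\cite{HP22}. We know of no earlier bound for arbitrary configurations of charges in a quantized
non-abelian field in which the self-energy cancels.

\subsection{Ideas of the proof}

\emph{Mirrors.} Put some charges in a box and reflect the box repeatedly in its faces, conjugating the
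charges each time. Call the energy per box of this periodic system the box energy. Reflection
positivity shows that cutting a box in two can only lower the total box energy. Once every charge has
a box of its own, further cuts trim that box to a cube centred at the charge. The reflections of this
cube form a rock-salt crystal. None of these steps has an error term, so no self-energy is lost.

\emph{Where to cut.} A charge at distance $s$ from a cut is attracted by its image, which costs about
$\alpha/s$. A cut must cross the whole box, so it will pass close to some charges. Random cuts give a
factor $\log(1/a)$, because $1/s$ is not integrable. We choose each cut according to the charges in the
box. For $n$ charges in a box of size $\ell$ the cost is then of order $n\log n/\ell$. The inverse
nearest-neighbour distances in the box add up to at least a multiple of $n^{4/3}/\ell$. This leaves
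enough room to sum over all scales.

\emph{Kinetic energy.} What remains is a nearest-neighbour potential that does not involve the field.
We bound it by the kinetic energy, for each configuration of the field separately.

\paragraph{Organization of the paper.} Sections~\ref{sec:model} and~\ref{sec:results} contain the
definitions and the statements. Section~\ref{sec:rp} develops the box energies, and
Section~\ref{sec:electro} the cutting procedure. Section~\ref{sec:kin} completes the stability proofs.
Section~\ref{sec:weak} treats weak bare coupling.

\section{The model}\label{sec:model}

\subsection{The gauge field and static charges}

Let $G$ be a nontrivial closed connected group of unitary matrices, with Lie algebra $\mathfrak g$. The
norm $|Y|^2=2\tr Y^\dagger Y$ on matrices defines a bi-invariant metric on $G$. Let $\{t_\sigma\}$ be an
orthonormal basis of $\mathfrak g$. An irreducible unitary representation $R$ has Hermitian generators
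$\tau^\sigma=iR(t_\sigma)$, Casimir constant $C_R=\sum_\sigma(\tau^\sigma)^2$ and conjugate $\bar R$.

Let $\T$ be a periodic cubic lattice in three dimensions with spacing $a$. In each direction the number
of sites is even and at least $4$. We write $\T_L$ if all sides have length $L$. Distances are taken in
the maximum norm. A gauge field $U$ assigns $U_{xy}=U_{yx}^{-1}\in G$ to each edge, and $U_p$ is the
product around a plaquette $p$. The Kogut--Susskind Hamiltonian~\cite{KS75} acts on square-integrable
functions of $U$ by
\[
H_f=\frac{g^2}{2a}\sum_e(-\Delta_e)+\frac1{2g^2a}\sum_p|U_p-1|^2 ,
\]
where $g>0$ and $\Delta_e$ is the Laplacian of $G$ in the variable $U_e$. A gauge transformation
$h=(h_x)$ sends $U$ to $U^h_{xy}=h_xU_{xy}h_y^{-1}$. The ground state of $H_f$ is unique and positive,
hence gauge invariant. Its energy is $E^0_\T$.

A \emph{configuration} $X$ is a list of sites $x_1,\dots,x_N$, which may coincide, with irreducible
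representations $R_1,\dots,R_N$. Let $\cH_X$ be the space of square-integrable functions of $U$, with
values in the tensor product of the representation spaces, that satisfy the Gauss law
\begin{equation}\label{eq:gauss}
\Psi(U^h)=\bigl(R_1(h_{x_1})\otimes\dots\otimes R_N(h_{x_N})\bigr)\Psi(U)\qquad\text{for all }h .
\end{equation}
Let $E_\T(X)$ be the lowest eigenvalue of $H_f$ on $\cH_X$, or $+\infty$ if $\cH_X=\{0\}$. The
\emph{static energy} of a configuration in $a\Z^3$ is
\[
\cV(X)=\liminf_{L\to\infty}\bigl(E_{\T_L}(X)-E^0_{\T_L}\bigr)\in[0,\infty].
\]
In limits over $L$, the ratio $L/a$ always runs through the powers of $2$. We write
$d_i=\min_{j\ne i}|x_i-x_j|_\infty$.

\subsection{The renormalized coupling and the self-energy}\label{sec:ren}

Two special configurations fix the renormalization. The first is a pair $R,\bar R$ at distance $\ell$
along a coordinate axis. Its static energy is the usual quark--antiquark potential $V_R(\ell)$. The
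second is the rock-salt crystal $X_\ell$, which has $R$ and $\bar R$ alternately on the points of
$\ell\Z^3$. For $\ell/a$ a positive even integer, its energy per charge is
\[
\epsilon_R(\ell)=\lim_{n\to\infty}\frac{E_{\T_{2n\ell}}(X_\ell)-E^0_{\T_{2n\ell}}}{(2n)^3}.
\]
We also set $\epsilon_R(0)=\epsilon_R(a)=0$. We shall see that the limit exists, that $\epsilon_R$ is
nondecreasing, and that
\begin{equation}\label{eq:basic}
0\le2\epsilon_R(\ell)\le V_R(\ell)\le\frac{g^2C_R\,\ell}{2a^2}.
\end{equation}
The \emph{running coupling} is the dimensionless number
\begin{equation}\label{eq:alpha}
\alpha_R(\ell)=\ell\,\bigl[V_R(\ell)-2\epsilon_R(\ell/2)\bigr]\ \ge0,\qquad\ell=2a,4a,8a,\dots
\end{equation}
To see what it measures, suppose that the charges had a constant self-energy and the pair potential
$\pm\alpha/r$. The self-energy would cancel in~\eqref{eq:alpha} for $\ell\ge4a$, leaving
$(2\mathsf M-1)\alpha\approx2.5\,\alpha$, where $\mathsf M$ is Madelung's constant. Defining a coupling
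by an observable that involves a single length is standard in lattice gauge theory~\cite{LWW91,So94}.

Fix a length $\ell_0\in\{2a,4a,8a,\dots\}$ and put
\begin{equation}\label{eq:ren}
\mu_R=\tfrac12V_R(\ell_0),\qquad\ab=\max_R\ \max_{\ell\le\ell_0}\ \alpha_R(\ell),
\end{equation}
where $R$ runs over the representations present. We write $\mu_i=\mu_{R_i}$. Thus energies are measured
from that of isolated static pairs of size $\ell_0$.

\subsection{Particles and Hamiltonians}

There are finitely many fermionic species. Species $k$ has a mass, an irreducible representation, and
an internal space $\mathfrak h_k$, which is the tensor product of the representation space with a
finite-dimensional space of spin and flavour. Let $q=\sum_k\dim\mathfrak h_k$. A state is a function of
$U$ with values in $\bigotimes_k\bigwedge^{N_k}\ell^2(\T_L;\mathfrak h_k)$ that
satisfies~\eqref{eq:gauss} for all positions of the $N=\sum_kN_k$ particles. The covariant Laplacian of
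a particle with representation $R$ is
\[
(p_U^2\psi)(x)=a^{-2}\sum_{y\sim x}\bigl(\psi(x)-R(U_{xy})\psi(y)\bigr),\qquad|p_U|=(p_U^2)^{1/2}.
\]

Let $U\mapsto\tilde U$ be any measurable map of gauge fields that commutes with gauge transformations.
It may be the identity. It may also smooth the field over a fixed physical distance, as the cutoff of
quantum electrodynamics does. No bound will depend on this choice. The Hamiltonian is~\eqref{eq:H}, with
$E^0=E^0_{\T_L}$ and one of the kinetic energies
\[
T_i=\frac{p_{\tilde U,i}^2}{2m_i},\qquad
T_i=\sqrt{p_{\tilde U,i}^2+m_i^2},\qquad
T_i=\frac{p_{\tilde U,i}^2+Z_U(x_i)}{2m_i}.
\]
These define the Schr\"odinger, relativistic and Pauli models. The masses are positive, except that
they may vanish in the relativistic model. The Zeeman term $Z_U(x)$ is a gauge-covariant Hermitian
matrix on the internal space, with
\begin{equation}\label{eq:zeeman}
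\|Z_U(x)\|\le\zeta\,a^{-2}\max_{p\ni x}|U_p-1|
\end{equation}
for some number $\zeta$. The usual lattice form of $\sigma\cdot B$ is of this type, for any gyromagnetic
factor.

As in~\cite{LL05}, the field fills all of space while the particles occupy a finite region. Accordingly
the ground state energy is
\[
\cE_N=\inf_\Omega\ \liminf_{L\to\infty}\ \inf_\Psi\ \langle\Psi,H\Psi\rangle ,
\]
where $\Omega$ runs over the finite subsets of $a\Z^3$, and $\Psi$ over the normalized states of finite
energy with all particles in $\Omega$.

\section{Main results}\label{sec:results}

Unless stated otherwise, $G$, $g$, $a$, $\ell_0$, the representations and $N\ge2$ are arbitrary.

\subsection{Static charges}

\begin{theorem}[Comparison with crystals]\label{thm:crystal}
For every configuration $X$ there are lengths $s_i\in\{0,a,2a,\dots\}$, depending only on the
positions, such that
\[
\cV(X)\ \ge\ \sum_{i=1}^N\epsilon_{R_i}(2s_i)\qquad\text{and}\qquad
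\sum_{i=1}^N\frac1{s_i+a}\ \le\ 5200\sum_{i=1}^N\frac1{d_i+a}.
\]
\end{theorem}

\begin{theorem}[Electrostatic inequality]\label{thm:electro}
For every configuration $X$,
\[
\cV(X)-\sum_{i=1}^N\mu_i\ \ge\ -\ab\sum_{i=1}^N\Bigl(\frac{2600}{d_i+a}+\frac1{\ell_0}\Bigr).
\]
\end{theorem}

\subsection{Moving particles}

Let $c_0$ be the universal constant of Proposition~\ref{prop:kin}, and put
\[
\lambda=2600\,c_0^{-1}q^{1/3}\,\ab .
\]

\begin{theorem}[Non-relativistic spinless fermions]\label{thm:S}
In the Schr\"odinger model, for every value of $\ab$,
\[
\cE_N\ \ge\ -\frac{\lambda^2}2\sum_{i=1}^Nm_i-\frac{\ab}{\ell_0}N .
\]
\end{theorem}

\begin{theorem}[Relativistic spinless fermions]\label{thm:R}
In the relativistic model, if $\lambda\le1$,
\[
\cE_N\ \ge\ \sqrt{1-\lambda^2}\,\sum_{i=1}^Nm_i-\frac{\ab}{\ell_0}N .
\]
\end{theorem}

\begin{theorem}[Fermions with spin]\label{thm:P}
In the Pauli model, let $\theta=4q\zeta g/(a\min_im_i)$. If $\theta\le1$, then
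\[
\cE_N\ \ge\ -\frac{\lambda^2}2\sum_{i=1}^Nm_i-\frac{\ab}{\ell_0}N-C(1+\ab)\frac\theta aN ,
\]
where $C$ depends only on $G$.
\end{theorem}

\subsection{Weak bare coupling}

Let $\Gamma$ be the Green function of the graph Laplacian on $\Z^3$, and let $e_1=(1,0,0)$.

\begin{theorem}[Coulomb law at weak coupling]\label{thm:weak}
Let $R$ be nontrivial. There are $g_0,C>0$, depending only on $G$ and $R$, such that for $g\le g_0$ and
$\ell\in\{2a,4a,8a,\dots\}$ with $\ell\le g^{-1/5}a$,
\[
\Bigl|V_R(\ell)-\frac{g^2C_R}a\bigl(\Gamma(0)-\Gamma(\ell e_1/a)\bigr)\Bigr|\le\frac{Cg^{11/5}}a,
\qquad\alpha_R(\ell)\le Cg^2 .
\]
If $\ell\le g^{-1/5}a/C$, then also $\alpha_R(\ell)\ge g^2/C$.
\end{theorem}

\subsection{Remarks on the results}

\begin{remark}[Bare parameters]
Choose $\ell_0$ as large as Theorem~\ref{thm:weak} allows. Then $\mu_R$ differs from the lattice Coulomb
self-energy $g^2C_R\Gamma(0)/2a$ by $O(g^{11/5}/a)$. If this explicit number is subtracted in place of
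$\mu_R$, Theorem~\ref{thm:S} gives
\[
\cE_N\ge-C\bigl(q^{2/3}Mg^4+g^{11/5}/a\bigr)N\qquad(g\le g_0),
\]
with $C$ depending on the group and the representations. The exponent $11/5$ and the numerical constants
above have not been optimized.
\end{remark}

\begin{remark}[The choice of coupling]
Up to a universal factor, no electrostatic inequality that covers crystals can have a smaller constant
than $\ab$. Suppose that for some $\kappa$ the energy per charge is at least
$\mu_R-\kappa((d+a)^{-1}+\ell_0^{-1})$, for the crystals of spacing $d$ and, with $d=0$, for a pair on
one site. Such a pair has energy $0$. Hence $\epsilon_R(\ell/2)\ge\mu_R-3\kappa/\ell$ for all
$\ell\le\ell_0$ in~\eqref{eq:alpha}. Since $V_R(\ell)\le V_R(\ell_0)$ (Section~\ref{sec:rp}), it follows
that $\ab\le6\kappa$.
\end{remark}

\subsection{Discussion}\label{sec:disc}

The cutoff is removed by imposing a renormalization condition. Fix $\alpha_0>0$. For each small $g$,
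let $\ell_0/a$ be the largest power of $2$ for which $\ab\le\alpha_0$; if there is no largest one, it
may be taken as large as we please. By~\eqref{eq:basic}, $a/\ell_0\to0$ as $g\to0$. With $\ell_0$ as the
unit of length, the lattice spacing therefore tends to zero, while Theorems~\ref{thm:electro}
and~\ref{thm:S} hold with fixed constants. So does Theorem~\ref{thm:R}, if $\alpha_0$ is a small enough
multiple of $q^{-1/3}$.

This shows how quantization answers the collapse found in~\cite{RSS}. A classical field has one
coupling, which must be small. Here smallness is needed only below $\ell_0$. Everything that happens at
longer distances, including confinement, lowers the bound by at most $\alpha_0/\ell_0$ per particle.

For a simple group, perturbation theory predicts that $\ell_0/a$ grows exponentially in $1/g^2$, and
one expects $\ell_0$ to be comparable to the usual hadronic scales, such as that of~\cite{So94}. We prove
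only that $\ell_0/a$ grows at least like a power of $1/g$. The theorems do not depend on the true rate.
They reduce the many-body problem at a given length to the single function $\alpha_R$ at shorter lengths.
As in the abelian results, the masses are bare masses and the bounds are lower bounds. The additional
self-energy of a moving charge is not subtracted.

\subsection{Open problems}

\begin{enumerate}[leftmargin=2em,itemsep=2pt]
\item \emph{Spin.} Is there a version of Theorem~\ref{thm:P} that is uniform in $a$ when the Zeeman term
is smoothed over a fixed distance? The Dirac operator is not treated here.
\item \emph{Pair creation.} Our vacuum contains gluons only. It would be natural to add light
dynamical quarks in a reflection positive formulation.
\item \emph{Comparison of couplings.} Is $\ab$ controlled by the two-body force alone, uniformly in $a$?
\end{enumerate}

\section{Preliminaries: reflection positivity}\label{sec:rp}

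From now on $a=1$; the general case follows by scaling. A box is a product of three closed intervals
with integer endpoints. For a unit cube $c$ let $W_c=(4g^2)^{-1}\sum_{p\subset c}|U_p-1|^2$. Then
$H_f=K+\sum_cW_c$, where $K$ is the electric term.

We shall also need to switch off the magnetic energy in some cubes. A \emph{decoration} $D=(X,S)$
consists of a configuration $X$ and a set $S$ of unit cubes. Let $W'=\sum_{c\notin S}W_c$, and let
$E_\T(D)$ be the lowest eigenvalue of $K+W'$ on $\cH_X$. The \emph{mirror image} of a decoration in a
lattice plane is obtained by reflecting it and conjugating all representations. For $\beta>0$ and an
integer $J\ge1$ put
\[
Z_\T(D)=\Tr_{\cH_X}\bigl(e^{-\beta K/J}e^{-\beta W'/J}\bigr)^J\ \ge0 .
\]
By the Feynman--Kac formula and dominated convergence, this tends to $\Tr_{\cH_X}e^{-\beta(K+W')}$ as
$J\to\infty$. Hence
\begin{equation}\label{eq:limit}
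E_\T(D)=-\lim_{\beta\to\infty}\beta^{-1}\log\lim_{J\to\infty}Z_\T(D).
\end{equation}

The following lemma is the form of reflection positivity~\cite{OS78} that we use. A \emph{slab} is the
region between two parallel lattice planes, periodic in the other two directions.

\begin{lemma}[Spatial transfer operators]\label{lem:transfer}
Fix $\beta$, $J$, a coordinate direction and the cross-section of the torus. To each decorated slab
without charges on its two faces one can assign a Hilbert--Schmidt operator $A$, on a fixed Hilbert
space, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=1pt]
\item The mirror image of the slab has the operator $A^*$.
\item If two slabs are joined, and charges $Y$ are placed on the common face, the result has the
operator $A'M_YA''$. Here $\|M_Y\|\le\prod_{i\in Y}\dim R_i$ and $M_\emptyset=\1$.
\item If the two faces are identified to form a torus, then $Z_\T(D)=\Tr A$.
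\end{enumerate}
\end{lemma}

\begin{proof}
The projection onto $\cH_X$ is an average over gauge transformations. Let $\chi_i$ be the character of
$R_i$, and let $k>0$ be the convolution kernel of $e^{\beta g^2\Delta/2J}$ on $G$. Then
\[
Z_\T(D)=\int\prod_i\overline{\chi_i(h_{x_i})}\ \prod_e\kappa_e\prod_{c\notin S}\omega_c\ \,
dh\,dU(1)\cdots dU(J),
\]
where $U(0)=U(J)^h$ and
\[
\kappa_e=\prod_{t=1}^Jk\bigl(U_e(t-1)U_e(t)^{-1}\bigr),\qquad
\omega_c=\exp\Bigl(-\frac\beta J\sum_{t=1}^JW_c(U(t))\Bigr).
\]
The weight $\kappa_e$ depends only on the variables of $e$ and of its endpoints. It does not depend on
the orientation of $e$, because $k$ is invariant under conjugation and inversion. The weight $\omega_c$
depends only on the edges of $c$ and is invariant under the reflections of $c$.

Let $\xi$ denote all variables on the sites and edges of one lattice plane. The Hilbert space is
$L^2(d\xi)$. For the layer between planes $j$ and $j+1$, multiply the weights of its cubes and of the
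edges crossing it by the square roots of the weights of the edges in its two faces. Then integrate over
the variables of the crossing edges. The resulting kernel $\mathcal T_j(\xi,\xi')$ is bounded and real.
It is symmetric, by the invariances just noted. So $\mathcal T_j$ is self-adjoint and Hilbert--Schmidt.

Let $M_j$ be multiplication by $\prod\overline{\chi_i(h_{x_i})}$, the product being over the charges in
plane $j$. To the slab between planes $j$ and $j'$ assign
$A=\mathcal T_jM_{j+1}\mathcal T_{j+1}\cdots M_{j'-1}\mathcal T_{j'-1}$. Conjugating the representations
replaces $M_j$ by $M_j^*$, which gives (i). Property (ii) follows from $|\chi_i|\le\dim R_i$, and (iii)
is Fubini's theorem.
\end{proof}

As a first consequence we recover the monotonicity of $V_R$~\cite{Ba86}. For a pair at even distance
$\ell$ on $\T_L$,
\[
Z=\Tr\bigl(\mathcal T^\ell M\mathcal T^{L-\ell}M^*\bigr)=\sum_{m,n}|M_{mn}|^2\,|\nu_m|^\ell|\nu_n|^{L-\ell},
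\]
where $\nu_m$ are the eigenvalues of $\mathcal T$. This is convex in $\ell$. By the symmetry of the torus
it is invariant under $\ell\mapsto L-\ell$. So it is nonincreasing for $\ell\le L/2$, and $V_R$ is
nondecreasing on the positive even integers.

Let $D$ be a decoration of a box $Q$ with no charges on $\partial Q$. On a torus made of
$2n_1\times2n_2\times2n_3$ copies of $Q$, repeated mirror images of $D$ define a decoration $D^\per$.

\begin{lemma}[Chessboard estimate; cf.~\cite{FILS78}]\label{lem:chess}
Let $\T$ be tiled by $\mathcal N=8n_1n_2n_3$ copies of a box, as above.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=1pt]
\item If a decoration $D$ of $\T$ has no charges on the faces of the tiles, and $D_Q$ is its restriction
to the tile $Q$, then $E_\T(D)\ge\mathcal N^{-1}\sum_QE_\T(D_Q^\per)$.
\item For a fixed decorated box, $\mathcal N^{-1}E_\T(D^\per)$ is nondecreasing in each $n_k$.
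\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_p$ be the Schatten norm. By Lemma~\ref{lem:transfer},
\begin{equation}\label{eq:schatten}
\|A\|_{2n}^{2n}=\Tr(AA^*)^n
\end{equation}
is the value of $Z$ for $2n$ successive mirror images of the slab of $A$. Divide $\T$ into $2n_1$ slabs
along the first direction and use H\"older's inequality,
$|\Tr A_1\cdots A_{2n_1}|\le\prod_j\|A_j\|_{2n_1}$. Treat each factor in the same way in the second
direction, and then in the third. This gives $Z_\T(D)\le\prod_QZ_\T(D_Q^\per)^{1/\mathcal N}$, and (i)
follows from~\eqref{eq:limit}. Part (ii) holds because $\|A\|_{2n}$ is nonincreasing in $n$.
\end{proof}

In electrodynamics the magnetic energy of a bounded region is controlled by means of creation and
annihilation operators~\cite{BFG96}. The next lemma takes the place of that argument.

\begin{lemma}[Local magnetic energy]\label{lem:field}
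There is $e_*$, depending only on $G$, such that $0\le E^0_\T\le e_*|\T|$ and, for every set $S$ of unit
cubes,
\[
H_f-E^0_\T\ \ge\ \sum_{c\in S}(W_c-e_*)
\]
as forms on all functions of $U$.
\end{lemma}

\begin{proof}
For $g\le1$ use the trial function $\prod_e\phi(U_e)$, where $\phi$ is normalized, supported in
$|U-1|\le g$, and has $\|\nabla\phi\|^2\le Cg^{-2}$. On its support $|U_p-1|\le4g$. For $g>1$ use the
constant function. In both cases the energy is at most $e_*|\T|$.

Apply Lemma~\ref{lem:chess}(i) to $(\emptyset,S)$, with unit cubes as tiles. A cube in $S$ periodizes to
the operator $K\ge0$, and any other cube to $H_f$. So
$E_\T(\emptyset,S)\ge(1-|S|/|\T|)E^0_\T\ge E^0_\T-e_*|S|$. The ground state of $H_f-\sum_{c\in S}W_c$
among all functions of $U$ is unique and positive, hence gauge invariant. Its energy is therefore
$E_\T(\emptyset,S)$.
\end{proof}

Let $Y$ be a configuration in the interior of a box $Q$, and let $\T(Q,n)$ consist of $2n$ copies of
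$Q$ in each direction. The \emph{box energy} is
\[
e(Q,Y)=\lim_{n\to\infty}(2n)^{-3}\bigl(E_{\T(Q,n)}(Y^\per)-E^0_{\T(Q,n)}\bigr).
\]
Clearly $e(Q,\emptyset)=0$. For one charge $R$ at the centre of a cube of side $2s$, the box energy is
$\epsilon_R(2s)$.

\begin{lemma}[Cutting a box]\label{lem:box}
The limit $e(Q,Y)$ exists in $[0,\infty]$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=1pt]
\item Let a lattice plane cut $Q$ into $Q'$ and $Q''$, and let $Y'$ and $Y''$ be the charges in their
interiors. Then $e(Q,Y)\ge e(Q',Y')+e(Q'',Y'')$. Charges on the cut are discarded.
\item If $Y$ is one charge $R$ at distance at least $s\in\{1,2,\dots\}$ from $\partial Q$, then
$e(Q,Y)\ge\epsilon_R(2s)$.
\item If $Q$ is a cube whose side is a power of $2$, then $\cV(Y)\ge e(Q,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chess}(ii) for the empty unit cube, $E^0_\T/|\T|$ is nondecreasing in each side of
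$\T$. It is bounded by $e_*$, so it has a limit $e^0$ as all sides tend to infinity. The vacuum term in
the definition of $e(Q,Y)$ thus tends to $e^0|Q|$, where $|Q|$ is the volume. The other term is
nondecreasing in $n$. So the limit exists in $(-\infty,\infty]$.

(i) Periodize $Q$, $Q'$ and $Q''$ in the two directions parallel to the cut. This gives three slabs with
the same cross-section, whose operators satisfy $A=A'MA''$. Since the operator norm is at most any
Schatten norm,
\[
\|A\|_{2n}\le\|M\|\,\|A'\|_{2n}\,\|A''\|_{2n}.
\]
The bound on $\|M\|$ does not depend on $\beta$ or $J$. So~\eqref{eq:limit} and~\eqref{eq:schatten} give
\[
E_{\T(Q,n)}(Y^\per)\ge E_{\T(Q',n)}(Y'^{\,\per})+E_{\T(Q'',n)}(Y''^{\,\per}).
\]
Divide by $(2n)^3$, let $n\to\infty$, and subtract $e^0|Q|=e^0|Q'|+e^0|Q''|$. This proves (i). Cutting
$Q$ all the way down to unit cubes discards every charge, so $e(Q,Y)\ge0$.

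(ii) At most six cuts, each removing an empty box, leave the cube of side $2s$ centred at the charge.

(iii) Apply Lemma~\ref{lem:chess}(i) to $Y$ on $\T=\T(Q,n)$. All tiles but one are empty, so
$E_\T(Y)-E^0_\T\ge(2n)^{-3}(E_\T(Y^\per)-E^0_\T)$. Let $n\to\infty$.
\end{proof}

By (ii), $\epsilon_R$ is nondecreasing. Next, place a pair at even distance $\ell$ deep inside a large
cube and cut halfway between the charges. Then (iii), (i) and (ii) give
$V_R(\ell)\ge2\epsilon_R(\ell)$. The last inequality in~\eqref{eq:basic} comes from a trial state and is
proved at the start of Section~\ref{sec:weak}.

\section{The electrostatic inequality}\label{sec:electro}

Lemma~\ref{lem:box} allows only cuts that cross an entire box. These are known as guillotine cuts. Pach
and Tardos asked how many of a family of disjoint rectangles can be cut out intact in this
way~\cite{PT00}, and for squares a fixed fraction can~\cite{Ab15}. A fixed fraction is not enough for
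us, because each discarded charge costs its whole self-energy. We need to keep track of all the points.

Consider a sequence of cuts that divides a box $Q_0$ into boxes, each with at most one of the points
$x_i$ in its interior. Points are counted with multiplicity. The \emph{clearance} $s_i$ is the distance
from $x_i$ to the boundary of its final box, with $s_i=0$ if $x_i$ was discarded. Write $r_i=d_i+1$.

\begin{lemma}[Choice of the cuts]\label{lem:cut}
Let $x_1,\dots,x_N\in\Z^3$ lie in $Q_0$, with $x_i$ at distance at least $r_i$ from $\partial Q_0$. The
cuts can be chosen so that $\sum_i(s_i+1)^{-1}\le5200\sum_ir_i^{-1}$.
\end{lemma}

\begin{proof}
We cut every box $Q$ that has $n\ge2$ points in its interior. We write $i\in Q$ for these points. Let
$\ell=\ell_Q\ge2$ be the length of a longest side. The cut will be perpendicular to that side, at an
integer position $z$ in its closed middle third. There are at least $\ell/4$ such positions. Let
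$u_i(z)\in\{1,\dots,\ell\}$ be one plus the distance from $x_i$ to the cut. We choose $z$ to minimize
the cost $\sum_{i\in Q}u_i(z)^{-1}$, and call the minimum $\mathrm{cost}(Q)$.

Each face of the final box of $x_i$ lies in $\partial Q_0$, or in the cut of a box that had $x_i$ in its
interior. A discarded point contributes $1$ to the cost of the cut that discards it. Therefore
\begin{equation}\label{eq:costsum}
\sum_i\frac1{s_i+1}\le\sum_i\frac1{r_i}+\sum_Q\mathrm{cost}(Q).
\end{equation}

\emph{Step 1: one cut.} Let $\delta=\ell/16n$. Each function $u_i$ takes each value at most twice. So at
most $2\delta n=\ell/8$ positions have $u_i(z)\le\delta$ for some $i$, and at least $\ell/8$ positions
remain. The sum of their costs is at most
\[
2n\sum_{j\in\Z,\ \delta<j\le\ell}\frac1j\le2n\bigl(1+\log\min(\ell,16n)\bigr).
\]
Hence $\mathrm{cost}(Q)\le16n\ell^{-1}\bigl(1+\log\min(\ell,16n)\bigr)$.

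\emph{Step 2: many points have close neighbours.} Let $m=\lfloor(n/2)^{1/3}\rfloor\ge1$ and
$w=\min(\ell,m)$. Since $n\le16m^3$,
\[
1+\log\min(\ell,16n)\le1+\log(256\,w^3)\le7\sqrt w .
\]
Partition $Q$ into $m^3$ congruent cells. At most $m^3\le n/2$ points are alone in their cell. Each of
the others has $r_i\le1+\ell/m\le2\ell/w$. Thus $\sum_{i\in Q}r_i^{-1/2}\ge\frac n2(w/2\ell)^{1/2}$, and
Step~1 gives
\begin{equation}\label{eq:cost}
\mathrm{cost}(Q)\le\frac{112\,n\sqrt w}\ell\le224\sqrt2\,\sum_{i\in Q}(\ell_Qr_i)^{-1/2}.
\end{equation}

\emph{Step 3: summation over scales.} A cut reduces the side it divides to at most $\frac23$ of its
length. Since a longest side is always chosen, three successive cuts reduce $\ell_Q$ to at most
$\frac23\ell_Q$. In particular the procedure terminates. Fix $i$. The boxes that are cut and have $x_i$
in their interior form a nested chain. Each has a second interior point, so $\ell_Q\ge r_i$. Along the
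chain, therefore,
\[
\sum_Q\ell_Q^{-1/2}\le\frac{3\,r_i^{-1/2}}{1-\sqrt{2/3}}\le16.35\,r_i^{-1/2}.
\]
With~\eqref{eq:cost} this gives $\sum_Q\mathrm{cost}(Q)\le5180\sum_ir_i^{-1}$. Now
use~\eqref{eq:costsum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
Choose a cube $Q_0$ whose side is a power of $2$ and which is large enough for Lemma~\ref{lem:cut}. By
Lemma~\ref{lem:box}(iii), $\cV(X)\ge e(Q_0,X)$. Apply Lemma~\ref{lem:box}(i) to each cut of
Lemma~\ref{lem:cut}, and Lemma~\ref{lem:box}(ii) to each final box that contains a charge. Discarded
charges contribute $\epsilon_{R_i}(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:electro}]
We first show that
\begin{equation}\label{eq:eps}
\epsilon_R(\ell)\ge\mu_R-\frac{\ab}{2\ell},\qquad\ell=1,2,4,\dots,\ell_0/2 .
\end{equation}
For $\ell=\ell_0/2$ this follows from $\alpha_R(\ell_0)\le\ab$. If it holds for some $\ell\ge2$, then
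by~\eqref{eq:alpha} and~\eqref{eq:basic},
\[
\epsilon_R(\ell/2)\ge\tfrac12V_R(\ell)-\frac{\ab}{2\ell}\ge\epsilon_R(\ell)-\frac{\ab}{2\ell}
\ge\mu_R-\frac{\ab}\ell ,
\]
so it holds for $\ell/2$.

For an integer $s\ge1$, the largest power of $2$ not exceeding $2s$ is at least $s+1$. Let $\ell$ be the
smaller of this power and $\ell_0/2$. For $s=0$ let $\ell=1$. In both cases
\[
\epsilon_R(2s)\ge\epsilon_R(\ell)\ge\mu_R-\frac{\ab}{2(s+1)}-\frac{\ab}{\ell_0}.
\]
Insert this into Theorem~\ref{thm:crystal}.
\end{proof}

\section{Kinetic energy inequalities}\label{sec:kin}

In the continuum, the next bound is due to Fefferman and de la Llave~\cite{FL86} and Lieb and
Yau~\cite{LY88}, and with a non-abelian field to~\cite{RSS}. We need it on the lattice. We use the random
splitting into centres and satellites of~\cite{RSS}, which goes back to~\cite{LT84,LY88}. The one-body
estimate is then made by a decomposition in energy, in the spirit of Rumin~\cite{Ru11}.

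\begin{proposition}[Nearest-neighbour bound on the lattice]\label{prop:kin}
There is a universal $c_0>0$ such that, for $L$ a power of $2$ and every gauge field $U$ on $\T_L$,
\[
\sum_{i=1}^N|p_U|_i+\frac NL\ \ge\ c_0\,q^{-1/3}\sum_{i=1}^N\frac1{d_i+1}
\]
on $\bigotimes_k\bigwedge^{N_k}\ell^2(\T_L;\mathfrak h_k)$. Here $d_i$ is measured on the torus.
\end{proposition}

\begin{proof}
In this proof $C$ denotes universal constants, $L=2^\Lambda$, and $j,k\in\{0,\dots,\Lambda\}$. One-body
operators act on $\ell^2(\T_L;\C^q)$, the direct sum over the species.

\emph{Step 1: spectral projections.} Let $P_k$ be the spectral projection of $|p_U|$ for
$(2^{-k-1},2^{-k}]$ if $0<k<\Lambda$, for $(\frac12,\infty)$ if $k=0$, and for $[0,1/L]$ if
$k=\Lambda$. Since $0\le p_U^2\le12$,
\begin{equation}\label{eq:P}
\sum_kP_k=\1,\qquad\sum_k2^{-k}P_k\le2|p_U|+L^{-1},\qquad P_k\le e^{12}\exp(-4^kp_U^2).
\end{equation}
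Expanding in powers of the hopping term shows that the norm of $e^{-tp_U^2}(x,y)$ is at most the free
heat kernel of the torus. That kernel is the periodization of the heat kernel of $\Z^3$. For $t\ge1$ the
latter is at most $Ct^{-3/2}e^{-|x-y|_\infty/\sqrt t}$, as one sees by shifting the contour of the
Fourier integral by $i/\sqrt t$.

Let $S$ be a set of sites, and suppose that every cube of $8^k$ sites contains at most $m$ of them.
Schur's test, applied to $\1_S\exp(-4^kp_U^2)\1_S$, and the bound on the diagonal give
\begin{equation}\label{eq:schur}
\|\1_SP_k\|^2\le Cm\,8^{-k},\qquad\|\1_SP_k\|_2^2\le Cq\,|S|\,8^{-k}.
\end{equation}

\emph{Step 2: splitting.} Let $\Psi$ be normalized, and let $A_j$ be the expected number of particles
with $d_i<2^j$. Declare each particle a centre with probability $\frac12$, independently, and a
satellite otherwise. Sample the positions and internal indices of the centres from the marginal of
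$|\Psi|^2$. We write $\E$ for the expectation over both choices. With these variables fixed, $\Psi$
defines a normalized state of the satellites, antisymmetric within each species. Its one-body density
matrix $\gamma$ therefore satisfies $0\le\gamma\le\1$. Moreover
\[
n_k:=\E\Tr P_k\gamma=\tfrac12\Bigl\langle\Psi,\sum_i(P_k)_i\Psi\Bigr\rangle .
\]
Let $S_j$ be the set of sites at distance less than $2^j$ from some centre. For given positions, the
probability that $i$ is a satellite and a chosen nearest neighbour of $i$ is a centre equals $\frac14$.
So $A_j\le4\,\E\Tr\1_{S_j}\gamma$, and the triangle inequality gives
\begin{equation}\label{eq:triangle}
A_j^{1/2}\le2\sum_kb_{jk}^{1/2},\qquad b_{jk}=\E\|\1_{S_j}P_k\gamma^{1/2}\|_2^2\le n_k .
\end{equation}

\emph{Step 3: low energies.} Fix an integer $s\ge0$ and let $k\ge j+s$. Call a centre crowded if another
centre lies at distance less than $2^{k-s}$. Write $S_j=S'\cup S''$, where $S'$ comes from the crowded
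centres and $S''$ from the others. Each centre contributes at most $8^{j+1}$ sites, so
$\E|S'|\le8^{j+1}A_{k-s}$. The other centres are at least $2^{k-s}$ apart, so a cube of $8^k$ sites
contains at most $C8^{s+j}$ sites of $S''$. By~\eqref{eq:schur} and $\gamma\le\1$,
\begin{equation}\label{eq:low}
b_{jk}\le\E\bigl[\|\1_{S'}P_k\|_2^2+\|\1_{S''}P_k\|^2\Tr P_k\gamma\bigr]
\le C\,8^{j-k}\bigl(qA_{k-s}+8^sn_k\bigr).
\end{equation}

\emph{Step 4: absorption.} Put $u_j=(2^{-j}A_j)^{1/2}$ and $w_k=(2^{-k}n_k)^{1/2}$.
By~\eqref{eq:triangle} and~\eqref{eq:low},
\[
u_j\le2\sum_{k<j+s}2^{(k-j)/2}w_k
+C\sum_{k\ge j+s}2^{j-k}\bigl(q^{1/2}2^{-s/2}u_{k-s}+2^{3s/2}w_k\bigr).
\]
Young's inequality for sequences gives, in the $\ell^2$ norm,
\[
\|u\|\le C\,2^{s/2}\|w\|+C(q\,8^{-s})^{1/2}\|u\| .
\]
Take the smallest $s$ for which the last coefficient is at most $\frac12$. Then $2^s\le Cq^{1/3}$, and so
$\|u\|^2\le Cq^{1/3}\|w\|^2$. By~\eqref{eq:P}, $\|w\|^2\le\langle\sum_i|p_U|_i\rangle+N/L$. Finally, for
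each $i$ there is $j\le\Lambda$ with $d_i+1\le2^j<2(d_i+1)$. Hence
$\|u\|^2\ge\frac12\langle\sum_i(d_i+1)^{-1}\rangle$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:S} and~\ref{thm:R}]
Fix $\Omega$. For fixed positions, spins and flavours, a state belongs to $\cH_X$, and only finitely many
$X$ occur. So Theorem~\ref{thm:electro} gives, on states with all particles in $\Omega$,
\[
H_f-E^0_{\T_L}-\sum_i\mu_i\ge-\ab\sum_i\Bigl(\frac{2600}{d_i+1}+\frac1{\ell_0}\Bigr)-o(1),
\]
where $o(1)$ is a number that tends to $0$ as $L\to\infty$. For large $L$, distances in $\Omega$ are the
same on the torus as in $\Z^3$. For fixed $U$ the state is fermionic, so Proposition~\ref{prop:kin}
applies with the field $\tilde U$. Integrating over $U$, we obtain
\begin{equation}\label{eq:key}
H_f-E^0_{\T_L}-\sum_i\mu_i\ge-\lambda\sum_i|p_{\tilde U}|_i-\frac{\ab}{\ell_0}N-o(1).
\end{equation}
Theorem~\ref{thm:S} now follows from $p^2/2m\ge\lambda|p|-\lambda^2m/2$. Theorem~\ref{thm:R} follows from
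$\sqrt{p^2+m^2}\ge\lambda|p|+\sqrt{1-\lambda^2}\,m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
Fix the positions, and let $S$ be the set of unit cubes with a particle at a corner. Then $|S|\le8N$. By
antisymmetry we may assume that each site holds at most $q$ particles. We have
\[
\max_{p\ni x}|U_p-1|\le2g\Bigl(\sum_{c\ni x}W_c\Bigr)^{1/2}\le g\Bigl(1+\sum_{c\ni x}W_c\Bigr).
\]
By~\eqref{eq:zeeman} and Lemma~\ref{lem:field},
\[
\sum_i\frac{\|Z_U(x_i)\|}{2m_i}\le\frac{\zeta g}{2\min_im_i}\Bigl(N+8q\sum_{c\in S}W_c\Bigr)
\le\theta\bigl(H_f-E^0_{\T_L}\bigr)+\theta(1+8e_*)N .
\]
Apply~\eqref{eq:key} to the remaining fraction $1-\theta$ of the field energy. This leaves
$\theta\sum_i\mu_i$ uncancelled. By~\eqref{eq:eps} with $\ell=1$, we have $\mu_i\le\ab/2$. The rest of the
proof is that of Theorem~\ref{thm:S}.
\end{proof}

\section{Weak coupling: proof of Theorem~\ref{thm:weak}}\label{sec:weak}

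Let $\Psi_0$ be the normalized ground state of $H_f$, and $\langle\cdot\rangle_0$ the expectation with
respect to $\Psi_0^2$. Identify the colour space of a pair $R,\bar R$ at $x,y$ with the matrices on the
space of $R$. In this section $\|f\|$ denotes the Hilbert--Schmidt norm of such a matrix, scaled so that
$\|\1\|=1$. If $f$ is smooth and $f(U^h)=R(h_x)f(U)R(h_y)^{-1}$, then $f\Psi_0\in\cH_X$. Integration by
parts gives
\begin{equation}\label{eq:trial}
E_\T(X)-E^0_\T\le\frac{g^2}2\,\frac{\sum_e\langle\|\nabla_ef\|^2\rangle_0}{\langle\|f\|^2\rangle_0}.
\end{equation}
Let $U_\omega$ be the product of $U$ along a self-avoiding path $\omega$ from $x$ to $y$. Then
$\|R(U_\omega)\|=1$, and $\|\nabla_eR(U_\omega)\|^2$ equals $C_R$ for $e\in\omega$ and $0$ otherwise. The
straight path gives the last inequality in~\eqref{eq:basic}, for every $g$.

From now on $g$ is small, and $C$ denotes constants that depend only on $G$ and $R$. We use two facts
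about a cube $B$ of side $b$. First, put $W_B=\sum_{c\subset B}W_c$. In the complete axial gauge on $B$,
each edge variable is a product of at most $2b$ conjugates of plaquette variables. In this gauge,
therefore,
\begin{equation}\label{eq:axial}
|U_e-1|\le\delta_B:=4bg\,W_B^{1/2}\qquad\text{for all }e\subset B .
\end{equation}
Second, $\Gamma(x)=(4\pi|x|)^{-1}+O(|x|^{-3})$, with the Euclidean norm~\cite[Sect.~4.3]{LL10}. Let
$\Gamma_B\ge0$ be the Green function with Dirichlet condition on $\partial B$. By the maximum principle,
\begin{equation}\label{eq:green}
0\le\Gamma(x-y)-\Gamma_B(x,y)\le C/b
\end{equation}
for $x,y\in B$ with $x$ at distance at least $b/4$ from $\partial B$.

\begin{lemma}[Lower bound]\label{lem:lower}
Consider a family of cubes $B$ of side $b\le1/g$, with disjoint interiors, in a torus with sides at least
$2b$. Suppose that the interior of each cube contains either one charge $R$ or $\bar R$ at $x$, or a pair
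$R,\bar R$ at $x,y$, and that $X$ has no other charges. Put $v_B=C_R\Gamma_B(x,x)$ in the first case and
$v_B=C_R\bigl(\Gamma_B(x,x)+\Gamma_B(y,y)-2\Gamma_B(x,y)\bigr)$ in the second. Then
\[
E_\T(X)-E^0_\T\ge\sum_B\Bigl(\frac{g^2}2v_B-Cg^3b^{7/2}\Bigr).
\]
\end{lemma}

\begin{proof}
We keep the longitudinal electric energy, as in~\cite{RSS}, but cube by cube. Let $\Psi\in\cH_X$ be a
normalized ground state; it is smooth. A $\mathfrak g$-valued function $\varphi$, supported on the
interior sites of $B$, generates gauge transformations. The corresponding tangent vector at $U$ has
squared length
\[
D_U(\varphi)=\sum_{\text{edges }zz'}|\varphi(z)-U_{zz'}\varphi(z')U_{zz'}^{-1}|^2 .
\]
This form is positive definite; let $K_U$ be its inverse. By~\eqref{eq:gauss}, the derivative of $\Psi$
along the tangent vector is $\sum_iR_i(\varphi(x_i))\Psi$. Summing over a $D_U$-orthonormal basis, we
find that these directions contribute
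\[
F_B(U)=\sum_{i,j\in B}\sum_{\sigma,\sigma'}K_U^{\sigma\sigma'}(x_i,x_j)\,
\bigl\langle\tau_i^\sigma\Psi(U),\tau_j^{\sigma'}\Psi(U)\bigr\rangle
\]
to $|\nabla\Psi|^2$. The directions belonging to different cubes involve different edges, so they are
orthogonal. The function $|\Psi|$ is constant along all of them. Hence, almost everywhere,
\[
|\nabla\Psi|^2\ge|\nabla|\Psi||^2+\sum_BF_B .
\]

The function $F_B$ is gauge invariant, so we may evaluate it in the gauge~\eqref{eq:axial}. Let $D_1$ be
the form for $U\equiv1$. By Poincar\'e's inequality,
\[
D_U(\varphi)^{1/2}\le D_1(\varphi)^{1/2}+C\delta_B\|\varphi\|_{\ell^2}\le(1+Cb\delta_B)D_1(\varphi)^{1/2}.
\]
Thus $K_U\ge(1+Cb\delta_B)^{-2}\,\Gamma_B\otimes\1$. Now $F_B$ is the trace of $K_U$ against a Gram
matrix, so it is monotone in $K_U$. For a pair, the Cauchy--Schwarz inequality gives
$|\sum_\sigma\langle\tau_1^\sigma\Psi,\tau_2^\sigma\Psi\rangle|\le C_R|\Psi|^2$. Since $0\le v_B\le C$,
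in both cases
\[
F_B\ge(1+Cb\delta_B)^{-2}v_B|\Psi|^2\ge\bigl(v_B-Cgb^2W_B^{1/2}\bigr)|\Psi|^2 .
\]
Use $b^2W_B^{1/2}\le b^{7/2}+b^{1/2}W_B$. With $\eta=Cg^3b^{1/2}$, which is at most $1$ for small $g$,
\[
E_\T(X)-E^0_\T\ge\Bigl\langle|\Psi|,\Bigl(H_f-E^0_\T-\eta\sum_BW_B\Bigr)|\Psi|\Bigr\rangle
+\sum_B\Bigl(\frac{g^2}2v_B-Cg^3b^{7/2}\Bigr).
\]
By Lemma~\ref{lem:field}, $H_f-E^0_\T\ge\eta(H_f-E^0_\T)\ge\eta\sum_B(W_B-e_*b^3)$. This proves the
lemma.
\end{proof}

For the upper bound we average the parallel transport over random paths. A similar averaging is used for
spin systems in~\cite{GS22}.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $X$ be a pair $R,\bar R$ at distinct sites $x,y\in B$, both at distance at least $b/4$ from
$\partial B$. If $gb^4$ is small enough, then
\[
\cV(X)\le g^2C_R\bigl(\Gamma(0)-\Gamma(x-y)\bigr)+Cg^2\bigl(b^{-1}+gb^4\bigr).
\]
\end{lemma}

\begin{proof}
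\emph{Step 1: a current.} Regard the edges of $B$ as unit resistors, and let $j$ be the unit current from
$x$ to $y$; see~\cite[Chaps.~2 and~3]{LP16}. Its energy is
\[
\sum_ej_e^2=\sup_v\Bigl[2\bigl(v(x)-v(y)\bigr)-\|\nabla v\|_B^2\Bigr].
\]
Let $u=\Gamma(\cdot-x)-\Gamma(\cdot-y)$. Summation by parts gives
$v(x)-v(y)=\langle\nabla u,\nabla v\rangle_B+\sum_{\partial B}\rho\,v$. Here $\rho$ is the flux of $u$
through the edges that leave $B$, so $|\rho|\le Cb^{-2}$ and $\sum\rho=0$. Write $v=u+w$, where we may
assume that $w$ has mean zero. The bracket becomes
\[
\|\nabla u\|_B^2+2\sum_{\partial B}\rho\,u+2\sum_{\partial B}\rho\,w-\|\nabla w\|_B^2 .
\]
The first term is at most $2(\Gamma(0)-\Gamma(x-y))$, and the second is at most $C/b$. The trace and
Poincar\'e inequalities give $\sum_{\partial B}w^2\le Cb\|\nabla w\|_B^2$, so the third is at most
$Cb^{-1/2}\|\nabla w\|_B$. Hence
\begin{equation}\label{eq:resist}
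\sum_ej_e^2\le2\bigl(\Gamma(0)-\Gamma(x-y)\bigr)+C/b .
\end{equation}

\emph{Step 2: the trial state.} Orient the edges so that $j_e\ge0$. The current is a gradient, so it has
no directed cycles. It is therefore a convex combination of directed self-avoiding paths from $x$ to $y$:
there are probabilities $\pi(\omega)$ with $\sum_{\omega\ni e}\pi(\omega)=j_e$. Let
$f=\sum_\omega\pi(\omega)R(U_\omega)$. By the triangle inequality, $\|\nabla_ef\|^2\le C_Rj_e^2$.

The function $\|f\|$ is gauge invariant. In the gauge~\eqref{eq:axial},
\[
\|f-\1\|\le C\delta_B\sum_\omega\pi(\omega)\,\mathrm{length}(\omega)=C\delta_B\sum_ej_e\le C\delta_Bb^{3/2},
\]
by the Cauchy--Schwarz inequality and~\eqref{eq:resist}. Lemma~\ref{lem:field} gives
$\langle W_B\rangle_0\le e_*b^3$, so $\langle\delta_B\rangle_0\le Cgb^{5/2}$. It follows that
$\langle\|f\|^2\rangle_0\ge1-Cgb^4$, uniformly in the torus. Insert these bounds into~\eqref{eq:trial}.
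\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Place the pair symmetrically in a cube of even side $b$ with $4g^{-1/5}\le b\le8g^{-1/5}$.
Lemmas~\ref{lem:lower} and~\ref{lem:upper}, together with~\eqref{eq:green}, give the estimate for
$V_R(\ell)$.

For $\ell\ge4$, apply Lemma~\ref{lem:lower} to the crystal of spacing $b=\ell/2$, with cubes centred at
the charges. With~\eqref{eq:green} this gives
\[
2\epsilon_R(\ell/2)\ge g^2C_R\Gamma(0)-Cg^2\ell^{-1}-Cg^3\ell^{7/2}.
\]
For $\ell=2$ the same inequality holds if $C$ is large enough. Hence, for $\ell\le g^{-1/5}$,
\[
\alpha_R(\ell)\le Cg^2\bigl(1+g^{1/5}\ell+g\ell^{9/2}\bigr)\le Cg^2 .
\]

For the lower bound, $\alpha_R(2)=2V_R(2)$, and by~\eqref{eq:basic},
$\alpha_R(\ell)\ge\ell\,(V_R(\ell)-V_R(\ell/2))$ for $\ell\ge4$. In terms of modified Bessel functions,
$\Gamma(ne_1)=\int_0^\infty e^{-6t}I_n(2t)I_0(2t)^2\,dt$, which is strictly decreasing in $n\ge0$. With
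the asymptotics of $\Gamma$ this gives $\Gamma(\ell e_1/2)-\Gamma(\ell e_1)\ge c/\ell$ for some $c>0$.
The estimate for $V_R$ now yields $\alpha_R(\ell)\ge g^2(cC_R-Cg^{1/5}\ell)$, which completes the proof.
\end{proof}

\end{document}
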